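\documentclass[a4paper,10pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\step}[2]{\par\medskip\noindent\textit{Step #1: #2. --- }}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\T}{\mathbb T}
\newcommand{\cG}{\mathcal G}\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\Span}{Span}

\title{Null-controllability of underactuated linear systems with constant
coefficients, of any order and in any dimension}
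\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the internal control of an arbitrary well-posed linear evolution system with constant coefficients on the torus $\T^d$. Diffusion, dispersion and transport may be mixed in any way, and there may be fewer controls than equations. Let $L(\rho)$ be the length of the longest progression of frequencies, in a given direction, along which an eigenvalue of the symbol stays within distance $\rho$ of a point of the imaginary axis. Under the Kalman rank condition, we prove that controls can be localized in every open set, in every time $T$ and at cost $\exp(CT^{-\alpha})$, if and only if $L(\rho)=O(\rho^{\alpha/(1+\alpha)})$ in every direction. On $\R^d$, this yields a necessary and sufficient algebraic condition for small-time null-controllability from all periodic open sets. We also estimate the minimal time when $L$ grows linearly, under a condition on the damped modes, and we classify all systems on the circle. The positive results rest on a new sharp spectral inequality for frequency sets defined by a polynomial inequality. The negative results use wave packets carried by an algebraic branch of eigenvalues.
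\end{abstract}

\section{Introduction}
\subsection{Context and state of the art}
The basic evolution equations have very different control properties. The heat equation is null-controllable from every open set in every time \cite{LR95,FI96}. The wave equation requires a geometric condition and a minimal time \cite{BLR92}. On flat tori, the Schr\"odinger equation is controllable from every open set in every time, for arithmetic reasons \cite{Jaf90,Kom92,AM14}; see \cite{LY26} for quantitative estimates, \cite{AFM15,VP22} for other dispersion relations, and \cite{Tau23} for periodic subsets of $\R^d$.

For systems with few controls, Kalman-type criteria are known when all the equations are of the same type \cite{ABDG09,LZ19,ALL26}. Mixed systems have been studied one class at a time, for instance thermoelasticity in \cite{LZ98}. Beauchard, Koenig and Le Balc'h \cite{BKL20} introduced a general class of parabolic-transport systems on the circle. Koenig and Lissy \cite{KL} showed that, for this class and beyond an explicit minimal time, smooth data are null-controllable exactly when the Kalman condition holds at each frequency. They present their work as a step towards a unified treatment of mixed systems.

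These results rely on a description of the high frequencies, which are sorted into parabolic, hyperbolic or dispersive families. A general system in several variables has no such description. Its eigenvalues cross, and their damping can take every size between $0$ and the order of the system, depending on the direction. We give here a criterion that needs no sorting. To our knowledge, none was available even for one equation with an arbitrary complex polynomial symbol.

\subsection{Presentation of the system under study}
Let $\T^d=\R^d/(2\pi\Z)^d$ and $D=-i\nabla$. Let $A(\xi)$ be an $N\times N$ matrix of complex polynomials in $\xi\in\R^d$, let $M$ be a constant $N\times m$ matrix, and let $\omega\subset\T^d$ be open and nonempty. We consider
\begin{equation}\label{Sys}\tag{Sys}
\partial_tf=A(D)f+Mu\mathbf 1_\omega\quad\text{in }(0,T)\times\T^d,\qquad f(0,\cdot)=f_0 .
\end{equation}
Our standing assumption is Petrovskii's condition of well-posedness:
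\begin{equation}\label{H}\tag{H}
\exists\sigma_0\ge0,\quad\forall n\in\Z^d,\quad\forall\lambda\in\Sp A(n),\qquad\Re\lambda\le\sigma_0 .
\end{equation}
It gives $|e^{tA(n)}|\le C(1+t|A(n)|)^{N-1}e^{\sigma_0t}$ for $t\ge0$, so \eqref{Sys} is solved by Fourier series for any distribution $f_0$. Set $[A|M]=(M\ AM\ \cdots\ A^{N-1}M)$. Null-controllability of smooth data requires
\begin{equation}\label{Kal}\tag{Kal}
\forall n\in\Z^d,\qquad\rank[A(n)|M]=N .
\end{equation}

We use two costs, with values in $[0,+\infty]$.
\begin{itemize}
\item $\cC_s(\omega,T)$ is the least $C$ such that each $f_0\in H^s(\T^d)^N$ can be steered to $0$ in time $T$ by a control with $\|u\|_{L^2}\le C\|f_0\|_{H^s}$.
\item The \emph{localization cost} $\cK(\omega,T)$ is the least $C$ with the following property. If a control $v$ acting on the whole torus steers $f_0$ to $0$ in time $T/2$, then a control $u$ acting on $\omega$ steers $f_0$ to $0$ in time $T$, with $\|u\|_{L^2}\le C\|v\|_{L^2}$.
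\end{itemize}
When both factors are finite,
\begin{equation}\label{eq-costs}
\cC_s(\omega,T)\le\cK(\omega,T)\,\cC_s(\T^d,T/2).
\end{equation}
Control from the whole torus is a family of independent finite-dimensional problems. All the analytic difficulty therefore lies in $\cK$.

\subsection{Main results}
A \emph{lattice} is a nonzero group $\Gamma=\Z^d\cap V$, where $V$ is a subspace of $\R^d$. Its annihilator $\Gamma^\perp=\{x\in\T^d:\forall n\in\Gamma,\ e^{in\cdot x}=1\}$ is a subtorus. For $E\subset\T^d$, set
\[
\cG(E)=\{\Gamma\text{ lattice}:\ E+\Gamma^\perp\ne\T^d\}.
\]
Thus $\Gamma\in\cG(E)$ when $E$ misses a translate of $\Gamma^\perp$. Let $\Gamma_R=\{n\in\Gamma:|n|\le R\}$. The \emph{width} of $S\subset\Z^d$ along $\Gamma$ is
\[
w_\Gamma(S)=\sup\{R\ge0:\ \exists n_0,\ n_0+\Gamma_R\subset S\},\qquad w_\Gamma(\emptyset)=0 .
\]
For $z\in\C$, $\rho>0$ and $\sigma\in\R$, define
\begin{gather*}
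S(z,\rho)=\{n\in\Z^d:\dist(z,\Sp A(n))\le\rho\},\\
L_\Gamma(\rho,\sigma)=\sup_{\tau\in\R}w_\Gamma\big(S(\sigma+i\tau,\rho)\big),\qquad L_\Gamma(\rho)=L_\Gamma(\rho,0).
\end{gather*}
On the circle, $L_\Z(\rho)$ has order $\rho^{1/2}$ for the heat and Schr\"odinger equations, and order $\rho/|\mu|$ for transport at speed $\mu$. The notation $O(\cdot)$, $o(\cdot)$ in $\rho$ refers to $\rho\to+\infty$.

\begin{theorem}\label{th-main}
Assume \eqref{H} and \eqref{Kal}. Let $\alpha>0$ and $\beta=\alpha/(1+\alpha)$. The following are equivalent.
\begin{enumerate}
\item[(i)] For every nonempty open $\omega$, there is $C$ such that $\cK(\omega,T)\le\exp(CT^{-\alpha})$ for $0<T\le1$.
\item[(ii)] $L_\Gamma(\rho)=O(\rho^\beta)$ for every lattice $\Gamma$ of rank one.
\end{enumerate}
For a given $\omega$, the bound in (i) holds if $L_\Gamma(\rho)=O(\rho^\beta)$ for all $\Gamma\in\cG(\omega)$, and only if $L_\Gamma(\rho)=O(\rho^\beta)$ for all $\Gamma\in\cG(\overline\omega)$.
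\end{theorem}

\begin{corollary}\label{cor-main}
Assume \eqref{H}.
\begin{enumerate}
\item[(a)] The bound $\cC_0(\omega,T)\le\exp(C_\omega T^{-\alpha})$, $0<T\le1$, holds for every nonempty open $\omega$ if and only if it holds for $\omega=\T^d$ and (ii) is satisfied.
\item[(b)] Assume (ii) and, for some $c,C>0$,
\begin{equation}\label{Kalq}
\forall n\in\Z^d,\qquad\det\big([A(n)|M][A(n)|M]^*\big)\ge c(1+|n|)^{-C}.
\end{equation}
Then there is $s$ such that $\cC_s(\omega,T)\le\exp(C_\omega T^{-\alpha})$ for all $\omega$ and all $0<T\le1$.
\end{enumerate}
\end{corollary}

\begin{remark}\label{rk-main}
\begin{itemize}
\item \eqref{Kal} implies \eqref{Kalq} when $d=1$. It also does when all coefficients are algebraic numbers, by Liouville's inequality.
\item The upper bound on $\cK$ does not use \eqref{Kal}, and it loses no derivative. If $\mathcal N(\omega,T)$ denotes the space of null-controllable data, it gives
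\[\mathcal N(\T^d,T/2)\subset\mathcal N(\omega,T)\subset\mathcal N(\T^d,T).\]
The outer spaces are given explicitly by the Gramians of the pairs $(A(n),M)$.
\end{itemize}
\end{remark}

On $\R^d$, the criterion becomes purely algebraic, and no cost needs to be prescribed. For a lattice $\Gamma$, let $\widetilde L_\Gamma(\rho)$ be the supremum of the $R\ge0$ for which there are $\tau\in\R$ and $\xi_0\in\R^d$ such that
\begin{equation}\label{eq-realbox}
\dist\big(i\tau,\Sp A(\xi_0+\xi)\big)\le\rho\qquad\text{for all }\xi\in\Span_\R\Gamma\text{ with }|\xi|\le R .
\end{equation}

\begin{theorem}\label{th-Rd}
Consider \eqref{Sys} on $\R^d$, and assume that \eqref{H} holds at all $\xi\in\R^d$. The following are equivalent.
\begin{enumerate}
\item[(i)] For every nonempty $(2\pi\Z)^d$-periodic open set $\omega$ and every $T>0$, there is $s$ such that every $f_0\in H^s(\R^d)^N$ can be steered to $0$ in time $T$ with an $L^2$ control.
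\item[(ii)] $\rank[A(\xi)|M]=N$ for all $\xi\in\R^d$, and $\widetilde L_\Gamma(\rho)=o(\rho)$ for every lattice $\Gamma$ of rank one.
\end{enumerate}
In that case $s$ does not depend on $(\omega,T)$, and the cost is at most $\exp(CT^{-\alpha})$ for $T\le1$, with $C$ and $\alpha$ depending on $\omega$.
\end{theorem}

We return to the torus. Linear growth of $L_\Gamma$ produces a minimal time. Set $l_\Gamma=\limsup_{\rho\to+\infty}L_\Gamma(\rho)/\rho\in[0,+\infty]$.

\begin{theorem}\label{th-time}
Assume \eqref{H} and \eqref{Kal}.
\begin{enumerate}
\item[(a)] For each $\Gamma\in\cG(\overline\omega)$, there is $c>0$ such that $\cK(\omega,T)=+\infty$ for $T<c\,l_\Gamma$.
\item[(b)] Assume that for each $\Gamma\in\cG(\omega)$ there is $\beta<1$ such that
\begin{equation}\label{Dmp}
L_\Gamma(\sigma/2,-\sigma)=O(\sigma^\beta)\qquad\text{as }\sigma\to+\infty .
\end{equation}
Then there are $C>0$ and a finite family $\cF\subset\cG(\omega)$ such that $\cK(\omega,T)<+\infty$ for $T>C\max_{\Gamma\in\cF}l_\Gamma$.
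\end{enumerate}
\end{theorem}

Condition \eqref{Dmp} always holds when $d=1$, and Corollary~\ref{cor-1d} classifies all systems on the circle. The positive statements above come from the following inequality, in which a maximum over an empty family is $0$.

\begin{theorem}\label{th-spec}
Let $\omega\subset\T^d$ be open and nonempty, and let $q\ge1$. There are $C>0$ and a finite family $\cF\subset\cG(\omega)$ with the following property. Let $P$ be any real polynomial of degree at most $q$, and let $S=\{n\in\Z^d:P(n)\ge0\}$. If $f\in L^2(\T^d)$ has its spectrum in $S$, then
\[
\|f\|_{L^2(\T^d)}\le\exp\Big(C\big(1+\max_{\Gamma\in\cF}w_\Gamma(S)\big)\Big)\|f\|_{L^2(\omega)} .
\]
\end{theorem}

For a ball, this is the inequality of Jerison and Lebeau \cite{JL99} on the torus. For a sphere, it is the uniform observability of toral eigenfunctions \cite{Jaf90,Kom92}. For the shell $\lambda\le|n|\le\lambda+W$ with $W\le\lambda$, the exponent is $C(1+\sqrt{\lambda W})$. The closest earlier inequalities we know concern finite unions of boxes \cite{EV}, and shells under conditions on the observation set or in dimension two \cite{GJM,JS26}.

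\subsection{Precise scope and organization of the article}
Several points are left open. On the torus, without \eqref{Dmp}, we do not know whether the necessary conditions $L_\Gamma=O(\rho)$ and $L_\Gamma=o(\rho)$ suffice in large and in small time respectively. Lattices in $\cG(\omega)\setminus\cG(\overline\omega)$ are a borderline case that we do not decide. Finally, Theorem~\ref{th-time} gives the minimal time only up to constants, whereas \cite{BKL20,KL} compute it exactly for their class.

Section~\ref{sec-prel} collects elementary facts. Section~\ref{sec-suff} contains the positive results. Its main new argument is in Section~\ref{ssec-spec}: we select a frequency by maximizing a weight that has a corner at every zero of a polynomial, and this corner allows us to propagate smallness along a line. The other tools are borrowed. Gaussian transforms come from analytic microlocal analysis \cite{Sj82}, and the induction over subtori is in the spirit of \cite{Kom92,AM14}. The sets $S(z,\rho)$ recall the resolvent and wave packet conditions of \cite{BZ04,RTTT05,DM12}, and the telescoping argument follows \cite{Mil10}.

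Section~\ref{sec-nec} proves the lower bounds with wave packets, which play the role of the solutions built in \cite{Koe20,KL}. Section~\ref{sec-app} treats $\R^d$, the circle and some examples. Appendix~\ref{app} proves a lemma on algebraic functions.

\section{Some notations and preliminary results}\label{sec-prel}
The torus carries its probability measure. We write $e_n(x)=e^{in\cdot x}$ and $\langle n\rangle=(1+|n|^2)^{1/2}$. For an interval $I$, let $\|v\|_I$ and $\|v\|_{I,\omega}$ be the norms of $L^2(I\times\T^d)$ and $L^2(I\times\omega)$.

We use the cut-off functions of Ehrenpreis \cite[Theorem 1.4.2]{Hor1}. Given a compact set, $\ell>0$ and an integer $j\ge1$, there is a smooth $0\le\chi\le1$, equal to $1$ on the set and supported in its open $\ell$-neighbourhood, such that
\begin{equation}\label{eq-cutoff}
|\partial^a\chi|\le(C_0j/\ell)^{|a|}\qquad\text{for }|a|\le j .
\end{equation}
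Here $C_0$ depends only on the dimension.

An \emph{adjoint solution} is a function $g(t)=e^{tA(D)^*}g_0$, where $g_0$ is a trigonometric polynomial.

\begin{lemma}\label{lem-dual}
$\cC_s(\omega,T)$ and $\cK(\omega,T)$ are the best constants, over all adjoint solutions, in
\[
\|g(T)\|_{H^{-s}}\le\cC_s\|M^*g\|_{(0,T),\omega},\qquad\|M^*g\|_{(T/2,T)}\le\cK\|M^*g\|_{(0,T),\omega}.
\]
If every $f_0\in H^s$ can be steered to $0$, then $\cC_s$ is finite.
\end{lemma}
\begin{proof}
A control $u$ steers $f_0$ to $0$ in time $T$ if and only if, for all $g$,
\[\langle f_0,g(T)\rangle+\int_0^T\langle u(t),\mathbf 1_\omega M^*g(T-t)\rangle\,dt=0 .\]
The claims on $\cC_s$ follow from the Hahn--Banach theorem and the uniform boundedness principle. For $\cK$, we must find $u$ whose pairing with each $M^*g(T-\cdot)$ on $(0,T)\times\omega$ equals that of $v$ on $(0,T/2)\times\T^d$. The Hahn--Banach theorem provides it when the inequality holds. Conversely, take $v=M^*g(T-\cdot)$. It has finitely many frequencies, so it steers some $f_0$ to $0$.
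\end{proof}

Let $p(\lambda,\xi)=\det(\lambda-A(\xi)^*)$. Let $\cV$ be the space of finite sums $v=\sum v_n(t)e_n$ with $p(\partial_t,n)v_n=0$ on $\R$. By the Cayley--Hamilton theorem, \emph{each component of $M^*g$ belongs to $\cV$}. This disposes of the matrix $M$. The roots of $p(\cdot,n)$ are the conjugates of the eigenvalues of $A(n)$, so they define the same functions $L_\Gamma$.

\begin{lemma}\label{lem-forward}
If $v\in\cV$, $a\in\R$ and $0<\ell\le\ell_0$, then $\|v\|_{(a,a+2\ell)}\le C\|v\|_{(a,a+\ell)}$, where $C$ depends only on $N$ and $\sigma_0\ell_0$.
\end{lemma}
\begin{proof}
We use Tur\'an's argument. Let $\Theta$ be the shift by $h=\ell/N$, and let $\lambda_i$ be the roots of $p(\cdot,n)$. Then $\prod_i(\Theta-e^{\lambda_ih})v_n=0$. Hence, for any $b$, the $L^2$ norm of $v_n$ on $(b+\ell,b+\ell+h)$ is at most $(1+e^{\sigma_0h})^N$ times its norm on $(b,b+\ell)$. Apply this $N$ times and sum over $n$.
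\end{proof}

\begin{lemma}\label{lem-whole}
Under \eqref{H} and \eqref{Kalq}, there are $s\ge0$ and $C$ such that $\cC_s(\T^d,T)\le CT^{-C}$ for $0<T\le1$.
\end{lemma}
\begin{proof}
Let $y(t)=M^*e^{tA(n)^*}X$ and $h=T/(1+|A(n)|)$. The function $t\mapsto y(ht)$ solves a monic differential equation of order $N$ with bounded coefficients. By compactness of the set of such equations,
\[
\sum_{j<N}|h^jy^{(j)}(0)|^2\le Ch^{-1}\int_0^h|y|^2 .
\]
By \eqref{Kalq}, $\sum_{j<N}|y^{(j)}(0)|^2=|[A(n)|M]^*X|^2\ge c\langle n\rangle^{-C}|X|^2$. As $|e^{TA(n)}|\le C\langle n\rangle^C$, Lemma~\ref{lem-dual} gives the result.
\end{proof}

\begin{lemma}\label{lem-shrink}
There is a nonempty open set $\omega'$ with $\overline{\omega'}\subset\omega$ and $\cG(\omega')=\cG(\omega)$.
\end{lemma}
\begin{proof}
Let $(\omega_j)$ be an increasing exhaustion of $\omega$ by nonempty open sets with closure in $\omega$. Suppose that for each $j$ there is $\Gamma_j\in\cG(\omega_j)\setminus\cG(\omega)$. Along a subsequence, $\mathbf 1_{\Gamma_j}\to\mathbf 1_\Gamma$ pointwise, for some subgroup $\Gamma$ of $\Z^d$. Since $\Gamma$ is finitely generated, $\Gamma\subset\Gamma_j$ for large $j$. Therefore $\omega+\Gamma^\perp\supset\omega+\Gamma_j^\perp=\T^d$, and by compactness $\omega_i+\Gamma^\perp=\T^d$ for some $i$.

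The Haar measure of $\Gamma_j^\perp$ has Fourier coefficients $\mathbf 1_{\Gamma_j}$, so it converges weakly to that of $\Gamma^\perp$. Hence, for each $\eps>0$, we have $\Gamma^\perp\subset\Gamma_j^\perp+B(0,\eps)$ for large $j$. For small $\eps$ and large $j$, also $\omega_i+B(0,\eps)\subset\omega_j$. Thus $\omega_j+\Gamma_j^\perp=\T^d$, a contradiction.
\end{proof}

If $\Gamma$ is a lattice of rank $r$, we write $\Gamma=B\Z^r$ with $B$ an integer $d\times r$ matrix, and set $\pi(x)=B^{\mathsf T}x$. The map $\pi\colon\T^d\to\T^r$ is open and onto, with kernel $\Gamma^\perp$.

\section{Sufficient conditions for null-controllability}\label{sec-suff}
\subsection{The spectral inequality}\label{ssec-spec}
\begin{prop}\label{prop-seq}
Fix $d$, $q$ and $\omega$. There is no sequence $(P_j,f_j,R_j)$ with all the following properties:
\begin{itemize}
\item $P_j$ is a real polynomial of degree at most $q$, and $R_j\to+\infty$;
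\item $S_j=\{P_j\ge0\}\cap\Z^d$ satisfies $w_\Gamma(S_j)=o(R_j)$ for each $\Gamma\in\cG(\omega)$;
\item $f_j\ne0$ has its spectrum in $S_j$, and $\|f_j\|_{L^2(\omega)}\le e^{-R_j}\|f_j\|_{L^2(\T^d)}$.
\end{itemize}
\end{prop}

This implies Theorem~\ref{th-spec}. Indeed, enumerate the countable set $\cG(\omega)$ and let $\cF_j$ consist of its first $j$ elements. If the theorem failed for every pair $(C,\cF)=(j,\cF_j)$, the counterexamples would form such a sequence, with $R_j=j(1+\max_{\Gamma\in\cF_j}w_\Gamma(S_j))$.

\begin{proof}[Proof of Proposition~\ref{prop-seq}]
We assume the result in all dimensions $1\le r<d$, and suppose that such a sequence exists. Then $\omega\ne\T^d$, so $\Z^d\in\cG(\omega)$. We drop the index $j$ and extract subsequences freely. Constants do not depend on $j$, and $j$ is large.

By Lemma~\ref{lem-shrink}, choose open sets $\omega''\Subset\omega'\Subset\omega$ with $\cG(\omega'')=\cG(\omega)$. Choose $\delta\in(0,1/2]$ and $\chi\in C_c^\infty(\omega;[0,1])$ equal to $1$ on $\omega'+B(0,\delta)$.

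\step{1}{Choice of an origin}
Let $a_n$ and $b_n$ be the Fourier coefficients of $f$ and $\chi f$. Since $\|\chi f\|_{L^2}\le e^{-R}\|f\|_{L^2}$,
\[
\sum_k\sum_n\big(|a_n|^2+e^{2R}|b_n|^2\big)\langle n-k\rangle^{-2d}\le C\sum_k|a_k|^2 .
\]
So, for some $k$ with $a_k\ne0$, the inner sum is at most $C|a_k|^2$. Replace $f$ by $e_{-k}f/a_k$ and translate $P$ accordingly. The widths do not change, and now
\begin{equation}\label{eq-origin}
a_0=1,\qquad|a_n|\le C\langle n\rangle^d,\qquad|b_n|\le Ce^{-R}\langle n\rangle^d .
\end{equation}

\step{2}{Gaussian transforms are small on $\omega'$}
For $\mu\in\R^d$ with $|\mu|\le R$, let $F_\mu=\sum_na_ne^{-|n-\mu|^2/(2R)}e_n$. By Poisson's formula, $F_\mu=f*G_\mu$, where
\[
G_\mu(y)=(2\pi R)^{d/2}\sum_{l\in\Z^d}e^{i\mu\cdot(y+2\pi l)}e^{-R|y+2\pi l|^2/2}.
\]
By \eqref{eq-origin}, $|(\chi f)*G_\mu|\le R^Ce^{-R}$. For $x\in\omega'$, the function $y\mapsto(1-\chi(y))G_\mu(x-y)$ has $C^{2d+2}$ norm at most $R^Ce^{-\delta^2R/2}$. Since $\sum|a_n|\langle n\rangle^{-2d-2}\le C$, its integral against $f$ satisfies a bound of the same form. Hence
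\begin{equation}\label{eq-small}
|F_\mu|\le e^{-\delta^2R/4}\qquad\text{on }\omega' .
\end{equation}

\step{3}{A weight with corners}
Since $w_{\Z^d}(S)=o(R)$, the polynomial $P$ is not zero. Divide $P(R\,\cdot)$ by its norm in the space of polynomials of degree at most $q$. Along a subsequence, the result converges to some $Q\ne0$. We have $Q\le0$ on $\R^d$, since otherwise $S$ would contain all the integer points of a ball of radius $cR$. Consequently, \emph{every limit of points $n_j/R_j$ with $n_j\in S_j$ is a zero of $Q$}.

Let $\Phi=\sum_a|\partial^aQ|$, the sum being over all multi-indices, and let $\mathbb B$ be the closed unit ball. There is $\Lambda\ge1$, depending only on $Q$, such that $\Phi\le\Lambda$ on $\mathbb B$ and the following holds. For each zero $\xi_0\in\mathbb B$ of $Q$, there are $y,\nu\in\R^d$ with $|y|,|\nu|\le\Lambda$ and $\nu\ne0$ such that
\begin{equation}\label{eq-corner}
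\Phi(\xi_0+\eta)\ge\Phi(\xi_0)+y\cdot\eta+|\nu\cdot\eta|-\Lambda|\eta|^2\qquad\text{whenever }\xi_0+\eta\in\mathbb B .
\end{equation}
Indeed, $Q$ vanishes at $\xi_0$ to a finite order. So some derivative $Q_1$ of $Q$, possibly $Q$ itself, satisfies $Q_1(\xi_0)=0$ and $\nu:=\nabla Q_1(\xi_0)\ne0$. The term $|Q_1|$ of $\Phi$ is at least $|\nu\cdot\eta|-C|\eta|^2$. Bound each other term from below by $\pm\partial^aQ$, with the sign that gives equality at $\xi_0$, and use Taylor's formula.

\step{4}{Selection of a frequency}
Set $\kappa=\delta^2/(32\Lambda)$, so that $\kappa\Lambda\le1/128$. Let $n_*$ maximize
\[
|a_n|\exp\big(\kappa R\,\Phi(n/R)-|n|^2/(4R)\big)\qquad\text{over }|n|\le R .
\]
The value at $n=0$ is at least $1$. Hence $n_*\in S$ and
\[|a_{n_*}|\ge\exp\big(-\kappa\Lambda R+|n_*|^2/(4R)\big).\]
We may assume that $n_*/R\to\xi_0$. Then $Q(\xi_0)=0$ by Step 3, and $|\xi_0|^2\le4\kappa\Lambda$ by \eqref{eq-origin}. Take $y$ and $\nu$ as in \eqref{eq-corner}, and set
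\[
\zeta=\xi_0/2+\kappa y,\qquad\mu=R\zeta,\qquad a_n'=a_ne^{-|n-\mu|^2/(2R)} .
\]
Both $|\zeta|$ and $|\xi_0-\zeta|$ are at most $2\sqrt{\kappa\Lambda}\le1/4$. Thus
\begin{equation}\label{eq-low}
|a'_{n_*}|\ge e^{-3\kappa\Lambda R-o(R)}\ge e^{-\delta^2R/8}.
\end{equation}
Let $|n|\le R$, and write $n/R=\xi=\xi_0+\eta$. By maximality and \eqref{eq-corner}, uniformly in $n$,
\begin{align*}
\frac1R\log\Big|\frac{a'_n}{a'_{n_*}}\Big|
&\le\kappa\big(\Phi(\xi_0)-\Phi(\xi)\big)+\frac{|\xi|^2-|\xi_0|^2}4-\frac{|\xi-\zeta|^2-|\xi_0-\zeta|^2}2+o(1)\\
&\le-\kappa|\nu\cdot\eta|+\big(\kappa\Lambda-\tfrac14\big)|\eta|^2+o(1).
\end{align*}
The linear terms have cancelled by the choice of $\zeta$, and $\kappa\Lambda<1/4$.

If $|n|>R$, then $|n-\mu|^2/(2R)\ge|n|/4$ and $\kappa|\nu\cdot(n-n_*)|\le|n|/64$. In that case \eqref{eq-origin} and \eqref{eq-low} give
\[|a'_n/a'_{n_*}|\,e^{\kappa|\nu\cdot(n-n_*)|}\le C\langle n\rangle^de^{-|n|/8}.\]

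Define $F=e_{-n_*}F_\mu/a'_{n_*}=\sum c_ne_n$. Its spectrum lies in $S-n_*$. The last two estimates, together with \eqref{eq-small} and \eqref{eq-low}, show that
\begin{equation}\label{eq-F}
c_0=1,\qquad\sum_n|c_n|e^{\kappa|\nu\cdot n|}\le e^{o(R)},\qquad|F|\le e^{-\delta^2R/8}\ \text{ on }\omega' .
\end{equation}

\step{5}{Propagation along $\nu$}
Let $\Gamma=\{n\in\Z^d:n\cdot\nu=0\}$. Its rank $r$ is less than $d$, and $H=\Gamma^\perp$ is the closure of $\R\nu$ in $\T^d$. If $x$ belongs to the compact set $\overline{\omega''}+H$, then the line $x+\R\nu$ meets $\omega'$. By compactness, there are $b,\eps>0$ such that, for each such $x$, some closed interval $J\subset[-b,b]$ of length $\eps$ satisfies $x+J\nu\subset\omega'$.

By \eqref{eq-F}, the function $z\mapsto F(x+z\nu)$ is holomorphic and bounded by $e^{o(R)}$ in the strip $|\Im z|<\kappa$. On $J$, it is bounded by $e^{-\delta^2R/8}$. If $0\notin J$, the harmonic measure of $J$ at $0$ in the strip slit along $J$ has a positive lower bound depending only on $\kappa$, $b$ and $\eps$. By the two-constants theorem, there is $\theta>0$, independent of $j$, such that
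\[
|F|\le e^{-\theta R}\qquad\text{on }\omega''+H .
\]

\step{6}{Reduction of the dimension}
The average of $F$ over the translations by $H$ is $\sum_{n\in\Gamma}c_ne_n$. It is also bounded by $e^{-\theta R}$ on $\omega''+H$. If $r=0$, this contradicts $c_0=1$.

Otherwise, write $\Gamma=B\Z^r$. The average equals $f_1\circ\pi$, where $f_1=\sum_{k\in\Z^r}c_{Bk}e_k$. This function has $L^2(\T^r)$ norm at least $1$, and it is bounded by $e^{-\theta R}$ on the open set $\omega_1=\pi(\omega'')$. Its spectrum lies in
\[S'=\{k\in\Z^r:P(n_*+Bk)\ge0\}.\]
Let $\Gamma_1\in\cG(\omega_1)$. Then $B\Gamma_1$ is a lattice of $\Z^d$ with annihilator $\pi^{-1}(\Gamma_1^\perp)$, so $B\Gamma_1\in\cG(\omega'')=\cG(\omega)$. Hence $w_{\Gamma_1}(S')\le Cw_{B\Gamma_1}(S)=o(R)$. The triples $(P(n_*+B\,\cdot),f_1,\theta R)$ therefore contradict the proposition in dimension $r$.
\end{proof}

\subsection{An interpolation inequality}
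From now on, $\cF$ is the family given by Theorem~\ref{th-spec} for $q=2N\max(1,\deg A)$. We set $L(\rho,\sigma)=\max_{\Gamma\in\cF}L_\Gamma(\rho,\sigma)$ and $L(\rho)=L(\rho,0)$.

\begin{prop}\label{prop-window}
There are $c,C>0$, depending only on $\omega$, $N$ and $\deg A$, with the following property. Let $I=(a,b)$, $0<\ell<|I|/2$, $\rho>0$ and $\sigma\in\R$, with $L(\rho,\sigma)<+\infty$. Then every $v\in\cV$ satisfies
\[
\|e^{-\sigma t}v\|_{(a+\ell,b-\ell)}\le e^{C(1+L(\rho,\sigma))}\Big(\|e^{-\sigma t}v\|_{I,\omega}+e^{-c\rho\ell}\|e^{-\sigma t}v\|_I\Big).
\]
\end{prop}
\begin{proof}
We do not use \eqref{H}. Replacing $v$ by $e^{-\sigma t}v$ and $p(\lambda,\xi)$ by $p(\lambda+\sigma,\xi)$, we may assume that $\sigma=0$. In this proof, $S(z,\rho)$ is defined from the roots of $p$. Set $\rho'=\rho/(2N^2)$.

\step{1}{Resonant frequencies}
Fix $\tau\in\R$. Write $p(i\tau+\rho's,\xi)=\sum_{k=0}^Np_k(\xi)s^k$, and let $P=N\sum_{k\ge1}|p_k|^2-|p_0|^2$. This is a real polynomial of degree at most $q$, and
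\[
S(i\tau,\rho')\subset\{P\ge0\}\cap\Z^d\subset S(i\tau,\rho).
\]
Indeed, a root with $|s|\le1$ forces $|p_0|\le\sum_{k\ge1}|p_k|$, and hence $P\ge0$. If all roots satisfy $|s|>2N^2$, then
\[\sum_{k\ge1}|p_k|\le\big((1+\tfrac1{2N^2})^N-1\big)|p_0|<|p_0|/N,\]
and hence $P<0$. So Theorem~\ref{th-spec} applies to functions with spectrum in $S(i\tau,\rho')$, with the constant $E=e^{C(1+L(\rho))}$.

\step{2}{Non-resonant frequencies}
Let $j=\lfloor c\rho\ell\rfloor$, where $c$ is chosen below. If $j=0$, the inequality is trivial. Otherwise, take $\chi\in C_c^\infty(I)$ equal to $1$ on $[a+\ell,b-\ell]$ and satisfying \eqref{eq-cutoff} up to order $Nj$. Let $U(\tau,\cdot)=\sum U_n(\tau)e_n$ be the Fourier transform in time of $\chi v$. Write $U=U^{\rm in}+U^{\rm out}$, where $U^{\rm in}(\tau,\cdot)$ keeps the frequencies in $S(i\tau,\rho')$.

Let $n\notin S(i\tau,\rho')$ and $y=e^{-i\tau t}v_n$. Then $\prod_{l=1}^N(1-\partial_t/\mu_l)y=0$, with all $|\mu_l|>\rho'$. Thus $y=r(\partial_t)y$, where $r(s)=1-\prod_l(1-s/\mu_l)$. Iterating,
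\[
y=r(\partial_t)^jy=\sum_{k=j}^{Nj}r_k\,\partial_t^ky,\qquad|r_k|\le2^{Nj}\rho'^{-k}.
\]
Integration by parts gives $|U_n(\tau)|\le2^{Nj}\sum_k\rho'^{-k}|\widehat{\chi^{(k)}v_n}(\tau)|$. Choose $c$ so that $C_0Nj/(\ell\rho')\le2^{-N}/e$. By Plancherel's theorem,
\[
\|U^{\rm out}\|_{L^2(\R\times\T^d)}\le C\,2^{Nj}\sum_{k\ge j}(2^{-N}/e)^k\|v\|_I\le Ce^{-c\rho\ell}\|v\|_I .
\]

\step{3}{Conclusion}
By Step 1, for each $\tau$,
\[\|U^{\rm in}(\tau)\|_{L^2(\T^d)}\le E\big(\|U(\tau)\|_{L^2(\omega)}+\|U^{\rm out}(\tau)\|_{L^2(\T^d)}\big).\]
Take the $L^2$ norm in $\tau$, and use Step 2 and Plancherel's theorem.
\end{proof}

\subsection{Null-controllability in small time}
\begin{prop}\label{prop-small}
Assume \eqref{H}, and that $L(\rho)\le C_1\rho^\beta$ for $\rho\ge1$, with $0<\beta<1$. Let $\alpha=\beta/(1-\beta)$. Then $\cK(\omega,T)\le\exp(CT^{-\alpha})$ for $0<T\le1$, where $C$ depends only on $\omega$, $N$, $\deg A$, $\sigma_0$, $\beta$ and $C_1$.
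\end{prop}
\begin{proof}
Let $v\in\cV$ and $\mathcal O=\|v\|_{(0,T),\omega}$. For $k\ge0$ and a constant $K\ge1$, set
\[
s_k=2^{-k-2}T,\quad X_k=\|v\|_{(s_k,T-s_k)},\quad\rho_k=(K/s_{k+1})^{1/(1-\beta)},\quad b_k=\rho_k^\beta .
\]
Then $\rho_ks_{k+1}=Kb_k$ and $b_{k+1}=2^\alpha b_k$. Proposition~\ref{prop-window}, with $\ell=s_{k+1}$, gives
\[X_k\le e^{C_2b_k}\big(\mathcal O+e^{-cKb_k}X_{k+1}\big),\]
where $C_2\ge1$ does not depend on $K$. Choose $K$ with $cK\ge2^{\alpha+1}C_2$. Then
\[
e^{-2C_2b_k}X_k\le e^{-C_2b_k}\mathcal O+e^{-2C_2b_{k+1}}X_{k+1}.
\]
The sequence $(X_k)$ is bounded. Summing over $k$, we get $X_0\le Ce^{2C_2b_0}\mathcal O$, with $b_0=(8K/T)^\alpha$. Lemma~\ref{lem-forward} gives $\|v\|_{(T/2,T)}\le CX_0$, and Lemma~\ref{lem-dual} concludes the proof.
\end{proof}

This proves the sufficient conditions in Theorem~\ref{th-main}. Indeed, every lattice $\Gamma$ contains a lattice $\Gamma'$ of rank one, and $L_\Gamma\le L_{\Gamma'}$. The sufficient conditions in Corollary~\ref{cor-main} follow from \eqref{eq-costs} and Lemma~\ref{lem-whole}.

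\subsection{Null-controllability in large time}
\begin{proof}[Proof of Theorem~\ref{th-time}(b)]
Fix $T>0$. Let $v\in\cV$ and $\mathcal O=\|v\|_{(0,T),\omega}$. As $\cF$ is finite, there is $\beta\in(0,1)$ such that $L(\sigma/2,-\sigma)\le C\sigma^\beta$ for large $\sigma$.

\step{1}{A backward estimate}
We claim that
\begin{equation}\label{eq-back}
\|v\|_{(T/8,T/4)}\le C_T\big(\mathcal O+\|v\|_{(T/4,T)}\big).
\end{equation}
We use a singular weight, as in Carleman estimates. Let $a=\beta/(1-\beta)$ and $\varphi(t)=-st^{-a}$. For $\eps\in(0,1]$ and $k\ge-1$, set
\begin{gather*}
t_k=\tfrac T4(1+\eps)^{-k},\qquad y_k=\|e^\varphi v\|_{(t_{k+1},t_k)},\\
\sigma_k'=\varphi'(t_k),\qquad E_k=\sigma_k't_k=a|\varphi(t_k)| .
\end{gather*}
Note that $(\sigma_k')^\beta=(sa)^{\beta-1}E_k$.

Let $k\ge0$. On $J_k=(t_{k+2},t_{k-1})$, the function $\varphi$ differs from its tangent at $t_k$ by at most $C_a\eps^2E_k$. Apply Proposition~\ref{prop-window} on $J_k$ with $\sigma=-\sigma_k'$, $\rho=\sigma_k'/2$ and $\ell=t_{k+1}-t_{k+2}\ge\eps t_k/4$. For large $s$, it gives
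\[
y_k\le e^{(C(sa)^{\beta-1}+2C_a\eps^2)E_k}\Big(\|e^\varphi v\|_{J_k,\omega}+e^{-c\eps E_k/8}(y_{k-1}+y_k+y_{k+1})\Big).
\]
Fix $\eps$ so small that $2C_a\eps^2\le c\eps/32$ and $c\eps/16\le2^{-a}/a$. Then fix $s$ so large that $C(sa)^{\beta-1}\le c\eps/32$ and $e^{-c\eps E_0/16}\le1/6$. We have $E_k\ge E_0$, and $\varphi\le-2^{-a}E_k/a$ on $J_k$. Therefore
\[
y_k\le\mathcal O+\tfrac16(y_{k-1}+y_k+y_{k+1})\qquad\text{for }k\ge0 .
\]
The sequence $(y_k)$ is bounded, so $\sup_{k\ge0}y_k\le2\mathcal O+y_{-1}/3$. Finitely many intervals $[t_{k+1},t_k]$ cover $(T/8,T/4)$, and \eqref{eq-back} follows.

\step{2}{Conclusion}
Let $X=\|v\|_{(T/4,3T/4)}$. By \eqref{eq-back} and Lemma~\ref{lem-forward}, $\|v\|_{(T/8,T)}\le C_T(\mathcal O+X)$. Proposition~\ref{prop-window} on $(T/8,7T/8)$, with $\ell=T/8$, gives
\[
X\le e^{C(1+L(\rho))}\big(\mathcal O+C_Te^{-c\rho T/8}(\mathcal O+X)\big).
\]
If $cT/8>C\max_{\Gamma\in\cF}l_\Gamma$, the coefficient of $X$ on the right is below $1/2$ for large $\rho$. Hence $\|v\|_{(T/2,T)}\le C_T'\mathcal O$, and Lemma~\ref{lem-dual} applies.
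\end{proof}

\section{Necessary conditions for null-controllability}\label{sec-nec}
In this section, $\Gamma=B\Z^r$ is a fixed lattice. Constants depend only on $B$, $\omega$, $N$, $M$ and $\deg A$.

\subsection{Construction of a branch of eigenvectors}
\begin{lemma}\label{lem-branch}
Assume that $n_0+\Gamma_R\subset S(i\tau,\rho)$ with $R\ge C$. Let $\mathcal A(\eta)$ be the polynomial extension to $\C^r$ of $\eta\in\R^r\mapsto A(n_0+B\eta)^*$. There is a ball $U\subset\C^r$, with real centre and radius $cR$, whose real points satisfy $|B\eta|\le R$. On $U$, there are holomorphic functions $\lambda$ and $X$, with $X$ nowhere zero, such that
\begin{gather*}
\mathcal AX=\lambda X,\qquad|\lambda+i\tau|\le C\rho,\\
\sup_U|X|\le C\inf_U|X|,\qquad\sup_U|M^*X|\le C\inf_U|M^*X| .
\end{gather*}
\end{lemma}
\begin{proof}
Let $p_1(\lambda,\eta)=\det(\lambda-\mathcal A(\eta))$. By Gauss's lemma, its square-free part in $\lambda$ is monic, with polynomial coefficients of bounded degree. So its discriminant $\Delta$ is a nonzero polynomial of bounded degree.

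Apply Lemma~\ref{lem-alg}, in the ball $|\eta|\le R/|B|$, to $\Delta$ and to the coefficients of $z\mapsto p_1(z-i\tau,\eta)$. We get a ball $U_1$ of radius $c_1R$ where $\Delta\ne0$. The roots of $p_1$ are therefore holomorphic on $U_1$. For large $R$, the ball $U_1$ contains an integer point. At that point, one of the roots, say $\lambda$, satisfies $|\lambda+i\tau|\le\rho$. By Lemma~\ref{lem-alg}(b), $|\lambda+i\tau|\le C\rho$ on all of $U_1$.

The maximal rank of $\lambda(\eta)-\mathcal A(\eta)$ on $U_1$ is less than $N$. Cramer's rule, applied with a minor of that size which is not identically zero, gives $X\not\equiv0$ with $\mathcal AX=\lambda X$. Each component of $X$ or of $M^*X$ has the form $Y(\lambda(\eta),\eta)$, with $Y$ a polynomial of bounded degree. It is thus a root of
\[z\mapsto\prod_l\big(z-Y(\lambda_l(\eta),\eta)\big),\]
where the $\lambda_l$ are the $N$ roots of $p_1$. The coefficients of this monic polynomial are symmetric in the $\lambda_l$, so they are polynomials in $\eta$ of bounded degree. Apply Lemma~\ref{lem-alg} to all these coefficients, inside $U_1$. This gives $U$ and the last two bounds. Since $X\not\equiv0$ on $U$, it vanishes nowhere on $U$.
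\end{proof}

\subsection{Lower bounds on the cost}
\begin{prop}\label{prop-lower}
Let $\Gamma\in\cG(\overline\omega)$, and assume that $n_0+\Gamma_R\subset S(i\tau,\rho)$ with $R\ge C$. For all $T>0$ and $s\ge0$,
\[
\sqrt T\,\cC_s(\omega,T)\ge(1+|n_0|+R)^{-s}e^{cR-C\rho T}.
\]
If \eqref{Kal} holds, then also $\cK(\omega,T)\ge e^{cR-C\rho T}$.
\end{prop}
\begin{proof}
Let $U$, $\lambda$ and $X$ be as in Lemma~\ref{lem-branch}. Call $\eta_1$ the centre of $U$ and $R_1$ its radius. Since $\Gamma\in\cG(\overline\omega)$, there is $y_0\in\T^r\setminus\pi(\overline\omega)$. So there is $\delta>0$ such that, for each $x\in\omega$, the point $y=\pi(x)-y_0$ has a coordinate with $|1-e^{iy_l}|\ge\delta$.

Let $j=\lfloor\eps R_1\rfloor$, where $\eps\in(0,1)$ is chosen below. Take $\psi\in C_c^\infty(B(\eta_1,R_1/2))$, equal to $1$ on $B(\eta_1,R_1/4)$ and satisfying \eqref{eq-cutoff} with $\ell=R_1/4$. The function
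\[
g(t,x)=\sum_{k\in\Z^r}\psi(k)e^{\lambda(k)t}X(k)e^{-ik\cdot y_0}e^{i(n_0+Bk)\cdot x}
\]
is an adjoint solution.

\step{1}{Upper bound on $\omega$}
Let $\Psi=\psi e^{\lambda t}M^*X$, where $0\le t\le T$. We have $|\Re\lambda|\le C\rho$ on $U$. The Cauchy estimates and Leibniz's rule give
\[|\partial_l^j\Psi|\le(C_3\eps)^je^{C\rho T}\sup_U|M^*X|,\]
with $C_3$ independent of $\eps$. Multiplying $\sum_k\Psi(k)e^{ik\cdot y}$ by $(1-e^{iy_l})^j$ replaces $\Psi$ by its $j$-th finite difference in the direction $l$. This difference obeys the same bound as $\partial_l^j\Psi$, and it is supported on at most $CR^r$ integer points. Choose $\eps$ with $C_3\eps\le\delta/e$. Then
\[
|M^*g|\le CR^re^{-j+C\rho T}\sup_U|M^*X|\qquad\text{on }(0,T)\times\omega .
\]

\step{2}{Lower bounds on the torus}
For large $R$, there is $k\in\Z^r$ with $\psi(k)=1$. By Parseval's identity and Lemma~\ref{lem-branch}, for $0\le t\le T$,
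\begin{gather*}
\|g(T)\|_{H^{-s}}\ge c(1+|n_0|+R)^{-s}e^{-C\rho T}\sup_U|X|,\\
\|M^*g(t)\|_{L^2}\ge ce^{-C\rho T}\sup_U|M^*X| .
\end{gather*}
Under \eqref{Kal}, the eigenvector $X(k)$ of $A(n_0+Bk)^*$ satisfies $M^*X(k)\ne0$. Compare these bounds with Step 1 and use Lemma~\ref{lem-dual}. For large $R$, the factor $CR^r$ is absorbed by decreasing $c$.
\end{proof}

\begin{proof}[End of the proofs of Theorems~\ref{th-main}, \ref{th-time} and Corollary~\ref{cor-main}]
Let $\Gamma\in\cG(\overline\omega)$. Suppose that $\cC_0(\omega,T)\le\exp(CT^{-\alpha})$ for $T\le1$, or that \eqref{Kal} holds and $\cK(\omega,T)$ satisfies this bound. Proposition~\ref{prop-lower} gives
\[L_\Gamma(\rho)\le C(T^{-\alpha}+\rho T)\qquad\text{for }0<T\le1 .\]
For $\rho\ge1$, the choice $T=\rho^{-1/(1+\alpha)}$ yields $L_\Gamma(\rho)\le C\rho^\beta$. Every lattice belongs to $\cG(\overline\omega)$ when $\omega$ is a small enough ball. This proves the necessary conditions in Theorem~\ref{th-main} and Corollary~\ref{cor-main}.

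If $\cK(\omega,T)<+\infty$ and \eqref{Kal} holds, the same proposition gives $cL_\Gamma(\rho)\le C\rho T+O(1)$. This is Theorem~\ref{th-time}(a).
\end{proof}

\section{Applications}\label{sec-app}
\subsection{Systems on the whole space}
We use three classical facts \cite[Appendix A.2]{Hor2}. Sets and functions defined from semialgebraic ones by quantifiers are semialgebraic. A real semialgebraic function of $\rho$ is, for large $\rho$, either zero or equivalent to some $c\rho^a$. A polynomial that is positive on $\R^d$ is bounded below by some $c\langle\xi\rangle^{-C}$.

\begin{proof}[Proof of Theorem~\ref{th-Rd}]
As in \cite{Tau23}, we use the Floquet--Bloch transform. It identifies $L^2(\R^d)$ with $L^2([0,1)^d_\theta;L^2(\T^d))$, commutes with $\mathbf 1_\omega$, and turns $A(D)$ into $A(D+\theta)$. Let $\cC_s^\theta$ and $L_\Gamma^\theta$ refer to the symbol $A(\cdot+\theta)$ on the torus. For a fixed trigonometric polynomial $g_0$, both sides of the observability inequality are continuous in $\theta$. By duality, null-controllability of $H^s(\R^d)^N$ is therefore equivalent to $\sup_\theta\cC_s^\theta(\omega,T)<+\infty$. The cost is comparable to this supremum.

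Assume (ii), and let $\Gamma$ have rank one. The function $\widetilde L_\Gamma$ is semialgebraic and $o(\rho)$, so it is $O(\rho^\beta)$ for some $\beta\in(0,1)$. Restricting the branch of Lemma~\ref{lem-branch} to the real points of $U$, we get
\[
\sup_\theta L_\Gamma^\theta(\rho)\le C\big(1+\widetilde L_\Gamma(C\rho)\big).
\]
The family $\cF$ is finite and independent of $\theta$, so Proposition~\ref{prop-small} applies uniformly in $\theta$. The Kalman determinant is a positive polynomial on $\R^d$, so \eqref{Kalq} and Lemma~\ref{lem-whole} hold uniformly too. Now \eqref{eq-costs} gives (i), with the stated cost.

Assume (i). Each Fourier mode of each fibre is then null-controllable, which gives the rank condition. Suppose that $\widetilde L_\Gamma$ is not $o(\rho)$ for some $\Gamma$. By semialgebraicity, there is $\eps>0$ such that \eqref{eq-realbox} has a solution $(\tau,\xi_0)$ with $R=\eps\rho$ for all large $\rho$. The infimum of $|\xi_0|$ over these solutions is semialgebraic in $\rho$, so we may take $|\xi_0|\le\rho^C$.

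Write $\xi_0=n_0+\theta$, and take for $\omega$ the periodization of a small ball. For every $s\ge0$, Proposition~\ref{prop-lower} gives
\[\sqrt T\,\sup_\theta\cC_s^\theta(\omega,T)\ge\rho^{-C's}e^{(c\eps-CT)\rho}.\]
If $T<c\eps/C$, letting $\rho\to+\infty$ contradicts (i).
\end{proof}

\subsection{Systems on the circle}
Let $d=1$. As $\xi\to\pm\infty$, the eigenvalues of $A(\xi)$ are given by convergent Puiseux series. Give a branch the exponent $\gamma'>0$ if it is equivalent to some $c|\xi|^{\gamma'}$ with $c\ne0$, and the exponent $0$ if it is bounded. Let $\gamma$ be the smallest exponent.

\begin{corollary}\label{cor-1d}
Assume \eqref{H} and \eqref{Kal}, and let $\omega\subset\T$ be open, nonempty and not dense. For all large enough $s$, exactly one of the following holds.
\begin{itemize}
\item $\gamma=0$, and $\cC_s(\omega,T)=+\infty$ for all $T$.
\item $\gamma=1$, and $\cC_s(\omega,T)$ is infinite for small $T$ and finite for large $T$.
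\item $\gamma>1$, and $\log\cC_s(\omega,T)\asymp T^{-1/(\gamma-1)}$ as $T\to0$.
\end{itemize}
\end{corollary}
\begin{proof}
Consider a branch of exponent at most $1$. It has the form $c_1\xi+O(1)$, or the form $c_1\xi+c_2\xi^\nu+o(|\xi|^\nu)$ with $c_2\ne0$ and $0<\nu<1$. Its analytic continuation to $\xi=ne^{i\pi k}$ is an eigenvalue of $A((-1)^kn)$. So \eqref{H} gives $\Re c_1=0$. In the second case, it then gives $\Re(c_2e^{i\pi\nu k})\le0$ for all $k\in\Z$, which is impossible. Hence such a branch has exponent $0$ or $1$, and its real part is bounded.

Consider now a branch of exponent $\gamma'\ge1$. Differentiating its series, we find $|\lambda(\xi)-\lambda(\xi')|\ge c|\xi-\xi'|^{\gamma'}$ for large $\xi,\xi'$ of the same sign. So it lies in a given disc of radius $\rho\ge1$ at no more than $C\rho^{1/\gamma'}$ integers. This proves \eqref{Dmp}, since only branches with $\gamma'>1$ have unbounded real part. It also gives $L_\Z(\rho)=O(\rho^{1/\gamma})$ when $\gamma\ge1$. The upper bounds now follow from Theorems~\ref{th-main} and~\ref{th-time}, Lemma~\ref{lem-whole} and \eqref{eq-costs}.

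For large $R$, a branch of exponent $\gamma$ shows that $S(0,CR^\gamma)$ contains some $n_0+\Z_R$ with $|n_0|\le3R$. By Proposition~\ref{prop-lower},
\[\sqrt T\,\cC_s(\omega,T)\ge(5R)^{-s}e^{cR-CR^\gamma T}.\]
If $\gamma\le1$, let $R\to+\infty$. If $\gamma>1$, take $R=\eps T^{-1/(\gamma-1)}$ with $\eps$ small.
\end{proof}

The systems of \cite{BKL20,KL} have $\gamma=1$ when all transport speeds are nonzero, and $\gamma=0$ otherwise.

\subsection{Examples in several dimensions}
\paragraph{Scalar equations.}
Let $A$ be a scalar polynomial of degree $q\ge2$ satisfying \eqref{H}, and let $M=1$. Assume that its principal part $A_q$ has no zero in $\Z^d\setminus\{0\}$. The $q$-th difference of $A$ with step $hk$ equals $q!\,h^qA_q(k)$, so $L_{\Z k}(\rho)=O(\rho^{1/q})$. Moreover, $S(0,\rho)$ contains a ball of radius $c\rho^{1/q}$. Hence $\log\cC_0(\omega,T)\asymp T^{-1/(q-1)}$ for every nonempty, non-dense open set $\omega$. This covers the classical equations, and also mixed symbols such as $-\xi_1^2+i\xi_2^2$, whatever the admissible lower-order terms.

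\paragraph{A cost exponent that depends on the control region.}
Consider $\partial_tf+\partial_1^3f-\partial_2^2f=u\mathbf 1_\omega$ on $\T^2$. The same computation gives $L_\Gamma(\rho)\asymp\rho^{1/2}$ for $\Gamma=\{0\}\times\Z$, and $L_\Gamma(\rho)\asymp\rho^{1/3}$ for all other lattices. If $\overline\omega$ misses a circle $\{x_2=c\}$, then $\log\cC_0\asymp T^{-1}$. If $\omega$ meets all these circles and is not dense, then $\log\cC_0\asymp T^{-1/2}$.

\paragraph{Isotropic systems.}
Assume \eqref{H}, and that $\det(\lambda-A(\xi))$ depends only on $\lambda$ and $|\xi|^2$. Assume also that all eigenvalues satisfy $|\lambda|\ge c|\xi|^2$ for large $\xi$. Use Puiseux series in the variable $|\xi|^2$, as in the proof of Corollary~\ref{cor-1d}. Outside a fixed ball, $S(z,\rho)$ is then contained in $N$ shells $\big||n|^2-r_l\big|\le C\rho$. Each shell contains $O(\rho^{1/2})$ integer points of any line. Thus $\cK(\omega,T)\le e^{C/T}$ for $T\le1$, for every $\omega$ and every $M$. This applies to $A(\xi)=|\xi|^2A_2+A_0$ with $A_2$ invertible, provided \eqref{H} holds. Heat and Schr\"odinger components and Jordan blocks may all be present.

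\paragraph{Ellipticity is not enough.}
Let
\[
A(\xi)=i\begin{pmatrix}\xi_1^2+\xi_2^2&\xi_1\xi_2\\\xi_1\xi_2&2\xi_1^2+\xi_2^2\end{pmatrix}.
\]
This symbol is elliptic, but for $|\xi_2|\ll\xi_1$ one of its eigenvalues is $i\xi_1^2+O(\xi_2^4/\xi_1^2)$. Apply Proposition~\ref{prop-lower} with $\Gamma=\{0\}\times\Z$, $n_0=(n,0)$, $R=\sqrt n$ and $\rho$ bounded. If $\overline\omega$ misses a circle $\{x_2=c\}$, then $\cC_s(\omega,T)=+\infty$ for all $s$, $T$ and $M$.

\paragraph{The role of arithmetic.}
Let $A(\xi)=-Q(\xi_1,\dots,\xi_{d-1})^2(1+|\xi|^2)$, where $Q$ has integer coefficients, and let $M=1$. If $Q$ has an integer zero, then $L_\Gamma\equiv+\infty$ for $\Gamma=\{0\}^{d-1}\times\Z$. Otherwise, $L_\Gamma(\rho)\le C\rho^{1/2}$ for all $\Gamma$ and $\rho\ge1$. By Matiyasevich's theorem \cite{Mat70}, no algorithm decides null-controllability from all open sets in this class. A criterion on tori thus has to involve the integer frequencies, unlike that of Theorem~\ref{th-Rd}.

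\appendix
\section{Algebraic functions of almost constant modulus}\label{app}
The next lemma is an elementary substitute for the doubling inequalities for algebraic functions of \cite{RY97}.

\begin{lemma}\label{lem-alg}
Given $r,q\ge1$, there are $c\in(0,1/2)$ and $C>0$ with the following property. Let $\mathcal P$ be a family of at most $q$ polynomials of degree at most $q$ on $\C^r$. Let $\eta_0\in\R^r$ and $R>0$. There is $\eta_1\in\R^r$, with $|\eta_1-\eta_0|\le R/2$, such that on $U=\{\eta\in\C^r:|\eta-\eta_1|<cR\}$:
\begin{enumerate}
\item[(a)] each $P\in\mathcal P$ satisfies $\sup_U|P|\le2\inf_U|P|$;
\item[(b)] if a continuous function $\phi$ solves a monic equation of degree at most $q$ whose other coefficients are in $\mathcal P$, then $\sup_U|\phi|\le C\inf_U|\phi|$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $\eta_0=0$ and $R=1$. For (a), discard the zero polynomials and normalize the others. The normalized families form a compact set, and the product of a family is a nonzero polynomial. So the maximum of its modulus on the real ball $|\eta|\le1/2$ has a uniform positive lower bound. At a point $\eta_1$ where this maximum is attained, each factor is uniformly bounded below. The gradients are uniformly bounded on the complex unit ball, and (a) follows.

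For (b), write the equation as $\sum_jP_j\phi^j=0$, with leading coefficient $1$. At a point where $\phi\ne0$, the two largest terms $P_j\phi^j$ and $P_l\phi^l$ are nonzero, and the ratio of their moduli lies in $[1/q,q]$. By (a), $\log|\phi|$ is then within $\log(4q)$ of the number
\[(l-j)^{-1}\log|P_j(\eta_1)/P_l(\eta_1)| .\]
Thus $|\phi|(U)$ is contained in the union of $\{0\}$ and of at most $(q+1)^2$ compact intervals of $(0,+\infty)$, each with endpoints in ratio $(4q)^2$. Since $|\phi|(U)$ is connected, either $\phi\equiv0$ or $\sup_U|\phi|\le(4q)^{2(q+1)^2}\inf_U|\phi|$.
\end{proof}

\end{document}
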